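\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Definition}[Proposition]{Definition}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\la{\langle}
\def\ra{\rangle}
\def\lam{\lambda}
\def\calS{\mathcal{S}}
\def\tM{\widetilde M}
\def\tO{\widetilde\Omega}
\def\Im{\mathrm{Im\,}}
\def\Re{\mathrm{Re\,}}

\begin{document}

\title[The dispersive estimate in the presence of trapping]{The dispersive estimate in the presence of trapping: from the top of a barrier to the pressure condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the Schr\"odinger evolution on a surface with Euclidean ends and hyperbolic trapping obeys the same $L^1\to L^\infty$ bound as in the plane, for all times and with no weights, cutoffs or loss of derivatives. In nonpositive curvature this happens if and only if the topological pressure of the trapped set at $1/2$ is negative. The simplest case is a surface of revolution with one neck, where each angular momentum scatters off a potential barrier. There the bound holds exactly when the top of the barrier is nondegenerate. In dimensions three and higher the bound forces a manifold with Euclidean ends to be flat.
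\end{abstract}

\maketitle

\section{Introduction}

We study the dispersive estimate
\begin{equation}\label{disp}
\|e^{it\Delta}\|_{L^1(M)\to L^\infty(M)}\le C\,|t|^{-n/2}
\end{equation}
on a Riemannian manifold $M$ of dimension $n\ge2$ such that
\begin{itemize}
\item $M$ is smooth, complete, connected and noncompact, with no boundary,
\item the complement of a compact set $M_1$ consists of finitely many \emph{Euclidean ends}, each isometric to $\{x\in\RR^n:|x|>1\}$.
\end{itemize}
The radius $1$ is only a normalization. The question is whether \eqref{disp} can survive the presence of trapped geodesics.

The model case is a surface of revolution $d\xi^2+f(\xi)^2d\theta^2$ with a single neck. At angular momentum $m$, the operator $-\Delta$ is equivalent to
\begin{equation}\label{Hm}
H_m=-\partial_\xi^2+\frac{m^2}{f^2}+\frac{f''}{2f}-\frac{f'^2}{4f^2}.
\end{equation}
With $\hbar=1/m$ this is a semiclassical Schr\"odinger operator with the barrier $V=f^{-2}$, and the closed geodesic at the neck sits at the \emph{top of the barrier}. Schlag, Soffer and Staubach \cite{SSS} proved decay for each fixed $m$ on manifolds with conical ends. As Costin, Park and Schlag \cite{CPS} explain, two tasks then remain: to control the evolution for all times as $\hbar\to0$, and to sum over the angular momenta. To this end they reduce the equation to Weber's equation near the top of the barrier, while \cite{CDST} treats zero energy. For waves on the Schwarzschild black hole the sum was carried out in \cite{DSS}, at the cost of spatial weights and several angular derivatives.

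We show that the sum costs nothing and that no symmetry is needed. What matters is the number of trapped geodesics, measured against their instability.

Let $K\subset SM$ be the \emph{trapped set}, that is, the set of unit vectors whose geodesics are bounded. If $K$ is hyperbolic, let $P(s)$ be the topological pressure on $K$ of $-s$ times the logarithm of the unstable Jacobian. The empty set counts as hyperbolic, with $P=-\infty$. For a geodesic arc $\gamma$, let $\Theta_\gamma\ge0$ be the absolute value of the Jacobian of the exponential map along $\gamma$. Thus $\Theta_\gamma=1$ in $\RR^n$, and $\Theta_\gamma=0$ means that the endpoints are conjugate. Put
\begin{equation}\label{defS}
\calS=\sup_{x,y\in M}\ \sum_{\gamma:\,y\to x}\Theta_\gamma^{-1/2}\ \in[1,\infty],
\end{equation}
where the sum runs over all geodesics from $y$ to $x$.

\begin{Theorem}\label{T1} Let $M$ be a manifold with Euclidean ends.

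\smallskip
{\bf 1.} If \eqref{disp} holds for all small $t>0$, then $\calS<\infty$. If in addition $n\ge3$, then $M$ is isometric to $\RR^n$.

\smallskip
{\bf 2.} If $n=2$ and $K$ is hyperbolic, then the following are equivalent:
\begin{enumerate}[\rm(a)]
\item \eqref{disp} holds for all $t\ne0$;
\item $\calS<\infty$;
\item $\inf_\gamma\Theta_\gamma>0$ and $P(1/2)<0$.
\end{enumerate}
When they hold, so does the free estimate for waves: for $\varphi\in C_c^\infty([\frac12,2])$, all $\Lambda>0$ and all $t$,
\begin{equation}\label{wave}
\big\|e^{it\sqrt{-\Delta}}\varphi(\sqrt{-\Delta}/\Lambda)\big\|_{L^1\to L^\infty}\le C_\varphi\,\Lambda^2\la\Lambda t\ra^{-1/2}.
\end{equation}

\smallskip
{\bf 3.} If $n=2$ and the curvature is nonpositive, then \eqref{disp} holds for all $t\ne0$ if and only if $K$ is hyperbolic and $P(1/2)<0$.
\end{Theorem}

On a surface, $P(1/2)<0$ says that $K$ has Hausdorff dimension less than $2$, see \cite{NZ}. Both signs of the pressure occur. Take a convex co-compact hyperbolic surface whose limit set has dimension $\delta$. Outside the convex core, replace the profile $c\cosh\xi$ of each funnel by a convex function which eventually has slope $1$. The resulting surface has Euclidean ends and nonpositive curvature, and $P(s)=\delta-s$. So \eqref{disp} holds on it precisely when $\delta<1/2$.

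For the barrier we obtain:

\begin{Corollary}\label{C2}
Let $f>0$ be smooth and convex, with a minimum at $\xi=0$ and $f'=\pm1$ for large $\pm\xi$. The surface $d\xi^2+f^2d\theta^2$ satisfies \eqref{disp} if and only if $f''(0)>0$. In that case
\begin{equation}\label{modes}
|e^{-itH_m}(\xi,\xi')|\le C\,|t|^{-1}\sqrt{f(\xi)f(\xi')}
\end{equation}
for all $t\neq0$, with $C$ independent of $m\in\mathbb Z$.
\end{Corollary}

The pressure condition goes back to Ikawa \cite{Ik}, and Nonnenmacher and Zworski \cite{NZ} showed that it gives a resonance-free strip. The closest predecessor of Theorem~\ref{T1} is the work of Burq, Guillarmou and Hassell \cite{BGH}. Under this condition they derive Strichartz estimates without loss from a microlocalized dispersive estimate which holds up to logarithmic times. They obtain the full dispersive estimate in constant negative curvature, where the kernel is explicit. Ingremeau \cite{In} used the pressure condition to write distorted plane waves, on compact sets, as convergent sums of WKB terms. Our parametrix is of the same kind, and is built on the universal cover as in B\'erard \cite{Be}. For dispersion without trapping, and the effect of focusing, see \cite{HZ,JZ}.

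Theorem~\ref{T1} differs from these results in two ways. First, the bound is uniform in both points, in frequency and in time. To our knowledge \eqref{disp} was not known on any non-flat manifold with Euclidean ends. Second, the pressure condition is \emph{necessary}. By contrast, on asymptotically hyperbolic surfaces it can be dropped from the Strichartz estimates \cite{HSTZ}.

The proof sums over geodesics instead of angular momenta, so it does not use the Weber normal form. The pressure condition makes Hadamard's parametrix summable at every real frequency, and no Ehrenfest time appears. The main obstacle lies far from $M_1$, where geometric optics breaks down for rays that barely meet the curved region. We avoid stationary phase there. Outgoing wave fronts turn out to be quantitatively convex, and van der Corput's lemma then gives exactly the free decay. For the converse we align the phases of many geodesics by Dirichlet's box principle, a device used for the local Weyl law in \cite{JP}.

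We need the ends to be exactly Euclidean, so neither the conical ends of \cite{SSS} nor the Schwarzschild metric is covered. When the curvature changes sign, we do not know whether $\calS<\infty$ by itself makes $K$ hyperbolic.

The geometric estimates are stated in \S\ref{geom} and proved in \S\ref{pfgeom}. The spectral measure is described in \S\ref{high} and \S\ref{low}, and the decay estimates follow in \S\ref{decay}. The converse statements are in \S\ref{nec}. Three appendices state the standard facts we use about Hankel functions, hyperbolic sets and the semiclassical propagator.

\section{The geometric amplitudes}\label{geom}

We write $|x|$ for the Euclidean radius in the ends, set $|x|=1$ on $M_1$, and let $M_r=\{|x|\le r\}$. A geodesic which leaves $M_r$ never returns. Throughout \S\ref{geom}--\S\ref{decay} we assume
\begin{equation}\label{standing}
n=2,\qquad K\text{ is hyperbolic},\qquad \Theta_\gamma\ge c_0>0\ \text{ for all }\gamma.
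\end{equation}
Constants depend only on $M$ and on the displayed indices.

Since there are no conjugate points, any two points $x,y$ of the universal cover $\tM$ are joined by a unique geodesic. Let $d=d(x,y)$ be its length, $\Theta=\Theta(x,y)$ its Jacobian and $J=d\,\Theta$. These functions are symmetric. In polar coordinates about $y$ the metric is $ds^2+J^2d\theta^2$. If $\kappa$ denotes the curvature and $u=\partial_sJ/J$, then
\begin{equation}\label{ric}
\partial_s^2J+\kappa J=0,\qquad \partial_su+u^2+\kappa=0.
\end{equation}
Hadamard's coefficients \cite[\S17.4]{Ho} are the smooth functions
\begin{equation}\label{had}
a_0=\Theta^{-1/2},\qquad a_\nu=\Theta^{-1/2}d^{-\nu}\int_0^d s^{\nu-1}\Theta^{1/2}\Delta a_{\nu-1}\,ds,
\end{equation}
where the integral is taken along the geodesic from $y$ to $x$.

Fix $\Omega=M_{40}$. Its preimage $\tO\subset\tM$ is geodesically convex. For a geodesic ending in $\Omega$, let $\ell$ be the length of the part which lies in $\Omega$. Then
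\begin{equation}\label{ell}
\ell=d-|y|+O(1).
\end{equation}

\begin{Proposition}\label{P3}
Let $x\in\tO$, $y\in\tM$ and $d\ge1$. Derivatives are taken in $x$.
\begin{enumerate}[\rm(i)]
\item We have $|\nabla^kd|+|\nabla^k\log\Theta|\le C_k$ for $k\ge1$, and
\[
|\nabla^ka_\nu|\le C_{k\nu}\,d^{-\nu}\la\ell\ra^\nu\,\Theta^{-1/2}\qquad(k,\nu\ge0).
\]
\item If $x$ lies over an end and $\partial_{|x|}d\ge0$, then $u\ge c_0^2/d$ at $x$.
\item If $\calS<\infty$, then $P(1/2)<0$. If $P(1/2)<0$, then for every $k$
\begin{equation}\label{sum}
\sup_{x\in\Omega,\ y\in M}\ \sum_{\gamma:\,y\to x}\la\ell_\gamma\ra^k\,\Theta_\gamma^{-1/2}<\infty.
\end{equation}
\end{enumerate}
\end{Proposition}

The proof occupies the next section. Note that $y$ may be arbitrarily far from $\Omega$. Part (iii) contains the implication (b)$\Rightarrow$(c) of Theorem~\ref{T1}, since (b) gives $\Theta_\gamma\ge\calS^{-2}$.

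\section{Proof of Proposition \ref{P3}}\label{pfgeom}

Parametrize the geodesic $\gamma$ from $y$ to $x$ by arclength, and put $s_0=\max(1,d-\ell)$. Either $s_0=1$ and $y$ lies over the compact set $M_{41}$, or the metric is flat near $\gamma([0,s_0])$. In both cases $J(s_0)\asymp s_0$.

\subsection{Growth of Jacobi fields}

\begin{Lemma}\label{L4}
There are $C,c,\epsilon>0$ such that $|u(s)|\le C$ for $s\ge1$, and
\begin{equation}\label{grow}
J(s')\ge c\,e^{\epsilon(s'-s)}J(s)\qquad(s_0\le s\le s'\le d).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\kappa\ge-k^2$. Since $u$ solves the Riccati equation on all of $(0,\infty)$, comparison gives $-k\le u\le k\coth ks$.

Let $\mathcal F\subset S\Omega\times\RR$ be the closure of the set of all pairs $(\gamma'(s_0),u(s_0))$. It is compact. Each $(v,u_0)\in\mathcal F$ determines a Jacobi field $j$ along the geodesic of $v$, with $j(0)=1$ and $j'(0)=u_0$. We claim that $j\ge c$ on $[0,\infty)$. Indeed, by \eqref{standing},
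\[
J(s_0+s)/J(s_0)\ge c_0(s_0+s)/(Cs_0)\ge c,
\]
and this passes to limits.

Let $\mathcal U$, the cones and $T_1$ be as in (B1) of Appendix B. If the geodesic of $v$ stays in $\Omega$ forever, then $(j,j')$ does not tend to zero, so it enters the cone at some time after $T_1$. This is an open condition and $\mathcal F$ is compact. Hence there is $T_2$ with the following property: whenever the geodesic of $v$ stays in $\Omega$ for time $T_2+T_1$, the vector $(j,j')$ lies in the cone at some time in $[T_1,T_2]$.

Consequently $|(J,J')|$ grows at a uniform exponential rate on $[s_0+T_2,d-T_1]$. As $u$ is bounded, $|(J,J')|\asymp J$, and $J$ changes by a bounded factor on the two remaining intervals.
\end{proof}

Let $z=\gamma(s)$ with $s_0\le s\le d$, and $j(\sigma)=J(s+\sigma)/J(s)$. Reduction of order and \eqref{grow} give $J(z,x)=j(d-s)\int_0^{d-s}j^{-2}\lesssim j(d-s)$. Since also $j(d-s)\gtrsim1$,
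\begin{equation}\label{super}
J(y,x)\gtrsim J(y,z)\,\big(1+J(z,x)\big).
\end{equation}

\subsection{Proof of (i)}

Use the orthonormal frame $X=\partial_s$, $Y=J^{-1}\partial_\theta$. It satisfies $\nabla_XX=\nabla_XY=0$, $\nabla_YX=uY$ and $\nabla_YY=-uX$. Thus $XY=YX-uY$, and by induction
\begin{equation}\label{comm}
(X+ku)\,Y^kf=Y^kXf+\sum_{i=1}^{k-1}c_{ki}\,(Y^{k-i}u)\,Y^if.
\end{equation}
For $k\ge1$ the operator $X+ku$ has the integrating factor $J^k$. By \eqref{grow}, a solution of $(X+ku)w=F$ on $[s_0,d]$ therefore satisfies
\begin{equation}\label{damp}
\sup|w|\lesssim|w(s_0)|+\sup|F|.
\end{equation}
All the initial values at $s_0$ which occur below are bounded, either by compactness or because $J=s$, $u=1/s$ and $a_\nu=0$ for $\nu\ge1$ near $\gamma(s_0)$.

First take $f=u$. By \eqref{ric} and \eqref{comm}, $(X+(k+2)u)Y^ku$ is a polynomial in the $Y^iu$ with $i<k$ and in the frame components of the covariant derivatives of $\kappa$. So all $Y^ku$ are bounded, by induction. Derivatives involving $X$ reduce to these by commuting and using \eqref{ric}. Hence frame derivatives and covariant derivatives control one another. Since $\nabla^2d=u\,Y\otimes Y$, this proves the bounds on $\nabla^kd$.

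Next take $f=\log J$, so that $Xf=u$. The same induction bounds $Y^k\log J$ for $k\ge1$, and with it $\nabla^k\log\Theta$.

Finally let $\beta_\nu=d^\nu\Theta^{1/2}a_\nu$. Then $\beta_0=1$, and \eqref{had} reads
\[
X\beta_\nu=d^{\nu-1}\Theta^{1/2}\Delta\big(d^{1-\nu}\Theta^{-1/2}\beta_{\nu-1}\big).
\]
The right side is a second order operator applied to $\beta_{\nu-1}$, and its coefficients are bounded with all derivatives. Suppose all derivatives of $\beta_{\nu-1}$ are $O(\la\ell\ra^{\nu-1})$. Integration over $[s_0,d]$ gives $\beta_\nu=O(\la\ell\ra^\nu)$, and \eqref{comm}, \eqref{damp} give the same bound for its derivatives. This proves (i).

\subsection{Proof of (ii)}

Beyond $x$ the geodesic is a straight ray in the end. Let $x_L$ be the point on it at distance $L$ from $x$, and let $z_\sigma$ be the point of $\gamma$ at distance $\sigma$ before $x$. As $L\to\infty$, the function $J(x_L,z_\sigma)/L$ converges to the Jacobi field $j(\sigma)$ with $j(0)=1$, $j'(0)=0$. By \eqref{standing}, $j\ge c_0$. Reduction of order gives
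\[
J(y,z_\sigma)=j(\sigma)j(d)\int_\sigma^dj^{-2}.
\]
Differentiating at $\sigma=0$ we find $u=\big(\int_0^dj^{-2}\big)^{-1}\ge c_0^2/d$.

\subsection{Proof of (iii)}

Let $w=(1+J)^{-1/2}$ on $\tO\times\tO$. By (i), symmetry and the convexity of $\tO$, the function $\log w$ is uniformly Lipschitz in each variable. So moving an endpoint by a bounded distance changes $w$ by a bounded factor. Let $\Gamma$ be the deck group. Fix $o\in\tO$ and $D\ge1$ such that every point of $\tO$ is within distance $D$ of $\Gamma o$, and put
\[
Z(T)=\sum_{\alpha\in\Gamma:\ |d(o,\alpha o)-T|\le2D}w(o,\alpha o).
\]

{\em 1. The exponential growth rate of $Z$ is $P(1/2)$.} Moving endpoints shows that $Z$ has the same growth rate as the left side of
\[
\iint_{\Omega\times\Omega}\ \sum_{\gamma:\,y\to x,\ T\le d_\gamma<T+1}J_\gamma^{-1/2}\,dx\,dy=\int_T^{T+1}\!\!\int_{\mathcal T(s)}J(v,s)^{1/2}\,dv\,ds.
\]
This identity is integration in polar coordinates. Here $\mathcal T(s)$ is the set of $v\in S\Omega$ whose geodesic stays in $\Omega$ for time $s$. For $s\ge1$, every normal Jacobi field is a combination of $J$ and $J\int_1^sJ^{-2}$, with coefficients controlled by its initial data. So Lemma~\ref{L4} gives $J(v,s)\asymp\|D\phi_s(v)\|$, where $\phi_s$ is the geodesic flow. The claim now follows from (B2).

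\smallskip
{\em 2. If $\calS<\infty$, then $P(1/2)<0$.} Since $w\le d^{-1/2}\Theta^{-1/2}$, we have $Z(T)\le\calS\,(T-2D)^{-1/2}$, which tends to zero. Let $T\ge1$ and $kT\le d(o,\alpha o)<(k+1)T$. Cut the geodesic from $o$ to $\alpha o$ into $k$ arcs of length $T$ and one shorter arc, and move each cut point to a nearest point of $\Gamma o$. By \eqref{super}, the sum of $w(o,\alpha o)$ over all such $\alpha$ is at most $C_T\,(CZ(T))^k$, where $C$ does not depend on $T$. Choose $T$ with $CZ(T)\le1/2$. Then $Z$ decays exponentially.

\smallskip
{\em 3. If $P(1/2)<0$, then \eqref{sum} holds.} Fix a lift of $y$. The geodesics in \eqref{sum} then correspond to the lifts of $x$. Those of length at most $1$ contribute $O(1)$. For the others, the points $z=\gamma(s_0)$ lie in a subset of $\tO$ of uniformly bounded diameter. Indeed, either they are at distance $1$ from $y$, or they lie on a single lift of the arc of $\partial\Omega$ which is visible from $y$. By \eqref{super} and $J(s_0)\asymp s_0$,
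\[
\Theta_\gamma^{-1/2}\lesssim(d/s_0)^{1/2}\,w(z,x)\lesssim\la\ell\ra^{1/2}\,w(z,x),\qquad \ell\le d(z,x)+1.
\]
Moving endpoints, we bound \eqref{sum} by $C\sum_{\alpha}\la d(o,\alpha o)\ra^{k+1}w(o,\alpha o)$. This is finite by step 1. \qed

\section{The spectral measure: the case of large $\lam$}\label{high}

Let $H=-\Delta$. We use the standard scattering theory for Euclidean ends, see \cite[Chapter 4]{DZ}. The spectrum of $H$ is purely absolutely continuous. The outgoing resolvent $R(\lam)=(H-\lam^2-i0)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ is analytic in $\lam>0$, and $R(\lam)f$ is the unique outgoing solution of $(H-\lam^2)v=f$. Stone's formula reads
\begin{equation}\label{stone}
F(\sqrt H)(x,y)=\frac2\pi\int_0^\infty F(\lam)\,\Im R(\lam;x,y)\,\lam\,d\lam.
\end{equation}
We shall decompose $\Im R(\lam;x,y)$, as a function of $\lam$, into terms of two types.

\begin{Definition}\label{D5}
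A \emph{wave of weight $W$} is a function $e^{i\lam\tau}c(\lam)$ with $\tau\in\RR$ and
\[
|c^{(k)}(\lam)|\le W\lam^{-k}\la\lam\tau\ra^{-1/2}\qquad(k\le2).
\]
An \emph{aperture integral of weight $W$} is a function
\begin{equation}\label{ap}
W(\rho_1\rho_2)^{-1/2}\int_Be^{\pm i\lam\Psi(z)}\sigma(\lam,z)\,dz,\qquad\rho_1,\rho_2\ge1.
\end{equation}
Here $B\subset\RR^2$ is a disc of radius at most $1$, and $|\partial_\lam^k\partial_z^\alpha\sigma|\le\lam^{-k}$ for $k\le2$, $|\alpha|\le1$. Moreover, for some constant unit vector $e$ we have on $B$
\begin{equation}\label{Psi}
\Psi\asymp\rho_1+\rho_2,\qquad|\nabla\Psi|\le2,\qquad\partial_e^2\Psi\gtrsim\rho_1^{-1}+\rho_2^{-1},
\end{equation}
with constants depending only on $M$.
\end{Definition}

\begin{Proposition}\label{P6}
Assume \eqref{standing} and $P(1/2)<0$. There are $\lam_1\ge1$ and $C$ such that for all $x\neq y$ in $M$, the function $\Im R(\lam;x,y)$ on $[\lam_1,\infty)$ is a sum of waves and aperture integrals whose weights add up to at most $C$.
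\end{Proposition}

The proof is given in \S\ref{param}--\S\ref{inv}. The point $x$ is fixed, and all bounds are uniform in $x$ and $y$.

\subsection{The parametrix}\label{param}

Let $F_\nu(\lam,d)$ be the functions of Appendix A. In particular $F_0$ is the outgoing Green function of the plane. For $z\in\Omega$ put
\[
U(z,y)=\sum_{\gamma:\,y\to z}U_\gamma,\qquad U_\gamma=\sum_{\nu=0}^3a_\nu F_\nu(\lam,d_\gamma),\qquad \mathcal E(z,y)=\sum_{\gamma:\,y\to z}(\Delta a_3)F_3(\lam,d_\gamma).
\]
Let $W_\gamma=\la\ell_\gamma\ra^3\Theta_\gamma^{-1/2}$. By Proposition~\ref{P3}(i) and (A1), for $\lam\ge1$ and $d_\gamma\ge1$ the term $U_\gamma$ equals $W_\gamma(\lam d_\gamma)^{-1/2}e^{i\lam d_\gamma}$ times a function which is bounded after any number of applications of $\lam\partial_\lam$ and $\nabla_z$. (The weight $W_\gamma$ is frozen at the center of any small disc in $z$.) By \eqref{sum} the series converge with all derivatives away from $z=y$. From \eqref{had} and (A2),
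\[
(H_z-\lam^2)\,U=\delta_y-\mathcal E.
\]

We now join $U$ to free outgoing waves. Choose the smallest $r=r(x,y)$ in $\{10,20,30\}$ such that neither $|x|$ nor $|y|$ lies in $(r-2,r+3)$. Let $\chi_r$ be a smooth radial cutoff, equal to $1$ on $M_r$ and supported in $M_{r+1}$, and write $\chi=\chi_2$. Let $R_0$ denote convolution with $F_0$, in each end separately. Put $G(z,y)=F_0(\lam,|z-y|)$ if $|y|>r$ and $z$ lies in the same end as $y$, and $G=0$ otherwise. Define
\begin{equation}\label{Q}
g=[\Delta,\chi_r](U-G),\qquad Q=\chi_rU+(1-\chi_r)G+(1-\chi)R_0g.
\end{equation}
Then $Q(\cdot,y)$ is outgoing, and
\[
(H-\lam^2)Q=\delta_y-h,\qquad h=\chi_r\mathcal E-[\Delta,\chi]R_0g.
\]
Since $h(\cdot,y)$ is supported in $\Omega$, uniqueness gives
\begin{equation}\label{RQ}
R(\lam;x,y)=Q(x,y)+\int_\Omega R(\lam;x,z)\,h(z,y)\,dz.
\end{equation}

\subsection{The source $g$ is outgoing}

\begin{Lemma}\label{L7}
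For $\lam\ge1$, the function $g$ is a sum of terms
\begin{equation}\label{gterm}
W\,(\lam/\rho_2)^{1/2}\,e^{i\lam d(z)}\,\sigma(\lam,z),\qquad|\partial_\lam^k\partial_z^\alpha\sigma|\le C_{k\alpha}\lam^{-k}.
\end{equation}
Each $\sigma$ is supported in a disc $B$ of a small fixed radius, centered in $\{r\le|z|\le r+1\}$. On $B$, the phase $d$ is the length of a geodesic from $y$, we have $d\asymp\rho_2\ge1$, and $\partial_{|z|}d\ge0$. Moreover $\sum W\la\rho_2-|y|\ra^k\le C_k$ for every $k$.
\end{Lemma}

\begin{proof}
Suppose first that $|y|\le r-2$. Then $G=0$, and every geodesic from $y$ is moving outward when it reaches the annulus.

Now let $|y|\ge r+3$, and let $z$ be near the annulus. Suppose a geodesic $\gamma$ from $y$ arrives at $z$ with $\partial_{|z|}d_\gamma<1/2$. Traced backward from $z$, it is a straight line which stays at distance at least $\frac{\sqrt3}2|z|>1$ from the origin of the end. So $y$ lies in that end, $\gamma$ is the segment $[y,z]$, and $U_\gamma=G$. Conversely, if $y$ and $z$ are in the same end and $\partial_{|z|}|z-y|<1/2$, then this segment is a geodesic of $M$.

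Take a smooth function $\vartheta$ with $\vartheta=0$ on $(-\infty,\frac14]$ and $\vartheta=1$ on $[\frac12,\infty)$. What we have just shown means that near the annulus
\[
U-G=\sum_\gamma\vartheta(\partial_{|z|}d_\gamma)\,U_\gamma-\vartheta(\partial_{|z|}|z-y|)\,G.
\]
We regard the last term as a planar geodesic with $\Theta=1$. Every term now has $\partial_{|z|}d\ge1/4$ on its support.

In both cases, apply $[\Delta,\chi_r]$ and a fine partition of unity. Since $\nabla^2d$ is bounded, $\partial_{|z|}d\ge0$ holds on the whole of each disc where the term does not vanish. The remaining bounds follow from Proposition~\ref{P3}(i), \eqref{ell} and \eqref{sum}.
\end{proof}

\begin{Lemma}\label{L8}
For $\lam\ge1$ and $k\le2$,
\begin{equation}\label{hsmall}
\big|\partial_\lam^k\big(e^{-i\lam|y|}h(z,y)\big)\big|\lesssim\lam^{-3}|y|^{-1/2}.
\end{equation}
\end{Lemma}

\begin{proof}
By Proposition~\ref{P3}(i) and (A1), each term of $\mathcal E$ is $O(\lam^{-3}\la d_\gamma\ra^{-1/2}W_\gamma)$, and $\la d_\gamma\ra\gtrsim|y|$. After multiplication by $e^{-i\lam|y|}$, a derivative in $\lam$ costs at most a factor $C\la\ell_\gamma\ra$, by \eqref{ell}. Now sum using \eqref{sum}.

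The function $[\Delta,\chi]R_0g$ is supported at points $z'$ with $2\le|z'|\le3$. The contribution of \eqref{gterm} to it is an integral in $z$ with phase $\lam(|z'-z|+d(z))$. The radial derivative of $|z'-z|+d(z)$ is at least $(|z|-3)/(|z|+3)\ge1/2$, and all its derivatives are bounded. Repeated integration by parts in $|z|$ gives any negative power of $\lam$. The factor $\rho_2^{-1/2}\lesssim|y|^{-1/2}$ is already present. Derivatives in $\lam$ cost powers of $\la\rho_2-|y|\ra$, which are summable by Lemma~\ref{L7}.
\end{proof}

\subsection{End of the proof of Proposition \ref{P6}}\label{inv}

We treat the terms of \eqref{Q} and \eqref{RQ} in turn.

\smallskip
{\em 1. The terms $\chi_rU$ and $(1-\chi_r)G$.} The $a_\nu$ are real. By (A1), $\Im U_\gamma$ is the sum of two waves, with $\tau=\pm d_\gamma$ and weight $O(W_\gamma)$. This includes the case $d_\gamma\le1$. The weights are summable by \eqref{sum}. The term $\Im G$ is similar.

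\smallskip
{\em 2. The term $(1-\chi)R_0g$.} Consider one term \eqref{gterm}, with $x$ in the same end as $B$. Let $\rho_1\ge1$ be the distance from $x$ to the center of $B$. By (A1), the contribution of this term has the form \eqref{ap}, with weight $O(W)$ and
\[
\Psi(z)=|x-z|+d(z).
\]
Let $n_1,n_2$ be unit normals at $z$ to the line from $x$ and to the geodesic from $y$. For a constant unit vector $e$,
\[
\partial_e^2\Psi=\frac{(e\cdot n_1)^2}{|x-z|}+u\,(e\cdot n_2)^2,
\]
and $u\gtrsim1/\rho_2$ by Proposition~\ref{P3}(ii). Choose $e$ with $|e\cdot n_i|\ge1/\sqrt2$ for $i=1,2$ at the center of $B$. The normals have bounded derivatives and $B$ is small, so $|e\cdot n_i|\ge1/2$ on $B$. This gives \eqref{Psi}. Taking the imaginary part produces two aperture integrals.

\smallskip
{\em 3. The remainder.} Consider $q=e^{-i\lam|x|}Q(x,\cdot)$ as an element of $L^1(\Omega)$. Estimating the three terms of \eqref{Q} by their size, we find
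\[
\|\partial_\lam^kq\|_{L^1(\Omega)}\lesssim|x|^{-1/2}\qquad(k\le2).
\]
By \eqref{RQ}, the function $p=e^{-i\lam|x|}R(\lam;x,\cdot)$ solves $p=q+ph$ in $L^1(\Omega)$. By \eqref{hsmall}, the operator $p\mapsto ph$ and its first two derivatives in $\lam$ have norm $O(\lam^{-3})$. So for $\lam\ge\lam_1$ large, $p$ satisfies the same bounds as $q$. Using \eqref{hsmall} once more, the integral in \eqref{RQ} equals
\[
e^{i\lam(|x|+|y|)}c(\lam),\qquad|c^{(k)}|\lesssim\lam^{-3}(|x||y|)^{-1/2}\quad(k\le2).
\]
As $|x|+|y|\le2|x||y|$, this is a wave of bounded weight, and so is its complex conjugate. \qed

\section{The case $\lam\lesssim1$}\label{low}

This section needs no assumption on the geodesics.

\begin{Proposition}\label{P9}
Let $n=2$ and $\lam_2>0$. On $(0,\lam_2]$, the function $\Im R(\lam;x,y)$ is a sum of boundedly many waves of bounded weight, uniformly in $x,y\in M$.
\end{Proposition}

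Fix an end $E$ and $\omega\in S^1$. Let $v_0=e^{i\lam\omega\cdot x}$ on $E$, and $v_0=0$ on the other ends. The distorted plane wave is
\[
v=(1-\chi)v_0-R(\lam)[\Delta,\chi]v_0=:(1-\chi)v_0+e^{i\lam|x|}\,b(\lam,\omega,x),
\]
and Green's formula gives the usual identity (see \cite[Chapter 4]{DZ})
\begin{equation}\label{plane}
\Im R(\lam;x,y)=\frac1{8\pi}\sum_E\int_{S^1}v(\lam,\omega,x)\,\overline{v(\lam,\omega,y)}\,d\omega.
\end{equation}

\begin{Lemma}\label{L10}
For $0<\lam\le\lam_2$ and all $k,l$,
\begin{equation}\label{bsym}
|\partial_\lam^k\partial_\omega^lb|\le C_{kl}\,\lam^{-k}\la\lam|x|\ra^{-1/2}.
\end{equation}
\end{Lemma}

The proof is found in \S\ref{pfL10}. Let us first deduce Proposition~\ref{P9}. Expand the product in \eqref{plane}. By (A3), the product of the two plane waves gives two waves with $\tau=\pm|x-y|$. By (A3) and \eqref{bsym}, the other products give terms $e^{i\lam(\pm|x|\pm|y|)}c(\lam)$ with
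\[
|c^{(k)}|\lesssim\lam^{-k}\la\lam|x|\ra^{-1/2}\la\lam|y|\ra^{-1/2}\lesssim\lam^{-k}\la\lam(|x|+|y|)\ra^{-1/2}.
\]
These are waves of bounded weight.

\subsection{Proof of Lemma \ref{L10}}\label{pfL10}

Put $L=\log(2+1/|\lam|)$. In each end, $v-v_0$ is outgoing. So for $|x|\ge3$ it equals $R_0g_0$, where $g_0=[\Delta,\chi](v-v_0)$. That is,
\begin{equation}\label{mono}
(v-v_0)(x)=F_0(\lam,|x|)\int g_0+\int\big(F_0(\lam,|x-z|)-F_0(\lam,|x|)\big)\,g_0(z)\,dz.
\end{equation}
Let $|x|\ge4$ and $|z|\le3$, and multiply by $e^{-i\lam|x|}$. By (A1), the difference in the second integral then satisfies the bounds \eqref{bsym}, and $F_0(\lam,|x|)$ satisfies them with an extra factor $L$. It therefore suffices to prove, in each end for the second bound,
\begin{equation}\label{inner}
\|\partial_\lam^k\partial_\omega^lv\|_{C^1(M_4)}\lesssim\lam^{-k},\qquad\Big|\partial_\lam^k\partial_\omega^l\int g_0\Big|\lesssim\lam^{-k}L^{-1}.
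\end{equation}
This is clear on compact subsets of $(0,\infty)$. For small $\lam$ we extend $v|_{M_5}$ holomorphically to the sector $|\arg\lam|<\pi/4$ and prove \eqref{inner} there with $k=0$. Cauchy's estimates then give all $k$.

On $M_5$ the function $v$ solves
\begin{equation}\label{bvp}
(H-\lam^2)v=0,\qquad(\partial_{|x|}+\mathcal N)v=(\partial_{|x|}+\mathcal N)v_0\quad\text{on }\partial M_5.
\end{equation}
Here $\mathcal N$ multiplies the $m$-th Fourier mode on each boundary circle by
\[
\mathcal N_m=-\lam\,H^{(1)\prime}_{|m|}(\zeta)/H^{(1)}_{|m|}(\zeta),\qquad\zeta=5\lam.
\]
For small $\lam$ in the sector, (A1) gives $5\mathcal N_0=L^{-1}+O(L^{-2})$. For $m\ge1$ we have $5\mathcal N_m=m-p_m$, where $p_m=\zeta H^{(1)}_{m-1}(\zeta)/H^{(1)}_m(\zeta)$. The Hankel recurrence gives $p_{m+1}=\zeta^2/(2m-p_m)$, and $p_1=O(\lam^2L)$. By induction, $|p_m|\le|\zeta|$ for all $m\geq1$.

Thus $\Re\mathcal N_m\gtrsim L^{-1}$ for all $m$. The sesquilinear form of \eqref{bvp} is bounded on $H^1(M_5)$ and holomorphic in $\lam$. By Poincar\'e's inequality, its real part is at least
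\[
\|\nabla v\|^2+cL^{-1}\|v\|_{L^2(\partial M_5)}^2-|\lam|^2\|v\|^2\gtrsim L^{-1}\|v\|^2_{H^1(M_5)}.
\]
On the boundary circle of $E$ we have $v_0=1+O(\lam)$. So the boundary datum in \eqref{bvp} is $O(L^{-1})$ in $L^2$, together with its derivatives in $\omega$. The Lax--Milgram lemma yields a unique solution, holomorphic in $\lam$, with $\|\partial_\omega^lv\|_{H^1(M_5)}\lesssim1$. Interior regularity gives the first bound in \eqref{inner}.

For the second, evaluate \eqref{mono}, which persists in the sector, at a point with $|x|=4$. The left side and the last integral are $O(1)$, while $|F_0(\lam,4)|\asymp L$. Hence $\int g_0=O(L^{-1})$, and likewise for its derivatives in $\omega$. \qed

\section{The dispersive estimates}\label{decay}

Assume (c) of Theorem~\ref{T1}. Take $\varphi\in C_c^\infty([\frac12,2])$. For the piece $\varphi(\lam/\Lambda)$ of \eqref{stone} we use Proposition~\ref{P6} if $\Lambda\ge2\lam_1$, and Proposition~\ref{P9} with $\lam_2=4\lam_1$ otherwise. The weights have a bounded sum. So it is enough to consider a single wave or aperture integral $A(\lam)$ of weight $1$. For an aperture integral we put $\tau=\rho_1+\rho_2$.

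\subsection{The Schr\"odinger evolution}

Choose $\varphi$ so that $\sum_{\Lambda\in2^{\mathbb Z}}\varphi(\lam/\Lambda)=1$, and let
\[
I_\Lambda=\int e^{-it\lam^2}\varphi(\lam/\Lambda)A(\lam)\,\lam\,d\lam.
\]
We must show that $\sum_\Lambda|I_\Lambda|\lesssim|t|^{-1}$. Call $\Lambda$ \emph{resonant} if $C^{-1}|\tau|\le\Lambda|t|\le C|\tau|$, where $C$ is a large constant. There are $O(1)$ resonant values.

\smallskip
{\em 1. Nonresonant $\Lambda$.} The derivative of the phase in $\lam$ has modulus $\gtrsim\Lambda|t|$. Two integrations by parts, at fixed $z$ in the case \eqref{ap}, give $|I_\Lambda|\lesssim\Lambda^2\la t\Lambda^2\ra^{-2}$. The sum over dyadic $\Lambda$ is $O(|t|^{-1})$.

\smallskip
{\em 2. Resonant $\Lambda$, waves.} Van der Corput's lemma (A4) gives
\[
|I_\Lambda|\lesssim|t|^{-1/2}\,\Lambda\,(\Lambda|\tau|)^{-1/2}\lesssim|t|^{-1}.
\]

{\em 3. Resonant $\Lambda$, aperture integrals.} Put $\sigma_1=\lam\varphi(\lam/\Lambda)\sigma$. Completing the square,
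\[
I_\Lambda=(\rho_1\rho_2)^{-1/2}\int_Be^{i\Psi^2/4t}\,\sigma_2(z)\,dz,\qquad\sigma_2(z)=\int e^{-it\eta^2}\sigma_1\Big(\eta\pm\frac{\Psi(z)}{2t},z\Big)\,d\eta.
\]
By (A4), $|\sigma_2|\lesssim\Lambda|t|^{-1/2}$. The same bound holds for $\nabla\sigma_2$, since a derivative falling on the first argument costs a factor $(\Lambda|t|)^{-1}\asymp\tau^{-1}\le1$. By \eqref{Psi},
\[
|\partial_e^2(\Psi^2/4t)|\ge\frac{\Psi\,\partial_e^2\Psi}{2|t|}\gtrsim\frac{\tau^2}{|t|\rho_1\rho_2}.
\]
Apply (A4) on each chord of $B$ parallel to $e$, and integrate trivially in the other variable. This gives
\[
|I_\Lambda|\lesssim(\rho_1\rho_2)^{-1/2}\cdot\Lambda|t|^{-1/2}\cdot\frac{(|t|\rho_1\rho_2)^{1/2}}{\tau}=\frac\Lambda\tau\lesssim|t|^{-1}.
\]
Hence (c) implies (a).

\subsection{The wave evolution}

Replace $e^{-it\lam^2}$ by $e^{it\lam}$ in $I_\Lambda$. If $|t|\ge C|\tau|$, two integrations by parts give the bound $\Lambda^2\la\Lambda t\ra^{-2}$. Otherwise we use $|A(\lam)|\lesssim\la\lam\tau\ra^{-1/2}$. For a wave this holds by definition. For an aperture integral it follows from (A4) along $e$, because
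\[
(\rho_1\rho_2)^{-1/2}\big(\lam(\rho_1^{-1}+\rho_2^{-1})\big)^{-1/2}=(\lam\tau)^{-1/2}.
\]
This proves \eqref{wave}.

\section{The necessary conditions}\label{nec}

We now drop \eqref{standing}. In \S\ref{conj}--\S\ref{rigid} the dimension is arbitrary, and we assume that
\begin{equation}\label{short}
\|e^{it\Delta}\|_{L^1\to L^\infty}\le C_0(4\pi t)^{-n/2}\qquad(0<t<t_0).
\end{equation}

\subsection{There are no conjugate points}\label{conj}

Let $\gamma$ be any geodesic arc. View it as the time-one trajectory of the Hamiltonian $|\xi|^2$ which starts at $(x_0,\xi_0)$. Let $\psi_t$ be the Gaussian in (C1). Its $L^1$ norm is $(2\pi\epsilon t)^{n/2}(1+o(1))$. Letting $t\to0$ in \eqref{short} and using (C1),
\[
|\det(\mathsf A+i\mathsf B/\epsilon)|^{-1/2}\le C_0(\epsilon/2)^{n/2},\quad\text{that is,}\quad|\det(\epsilon\mathsf A+i\mathsf B)|\ge2^nC_0^{-2}.
\]
Now let $\epsilon\to0$. Since $|\det\mathsf B|=2^n\Theta_\gamma$, we obtain $\Theta_\gamma\ge C_0^{-2}$.

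\subsection{The sum over geodesics converges}

Let $x\ne y$. Let $\varphi_0\in C_c^\infty(\RR)$ be even and nonnegative, with $\varphi_0=1$ on $[-1,1]$. Fix $T$. By \eqref{short} and (C2), for small $t>0$,
\[
\Big|\sum_{\gamma:\,y\to x}\varphi_0(d_\gamma/T)\,\Theta_\gamma^{-1/2}\,e^{id_\gamma^2/4t}\Big|\le C_{\varphi_0}C_0+o(1),
\]
where $C_{\varphi_0}$ does not depend on $T$, $x$ or $y$. The sum is finite. By Dirichlet's theorem on simultaneous approximation, there is a sequence $t\to0$ along which every $d_\gamma^2/4t$ in it tends to $0$ modulo $2\pi$. Hence $\sum_{d_\gamma\le T}\Theta_\gamma^{-1/2}\le C_{\varphi_0}C_0$. Let $T\to\infty$. The case $x=y$ follows by Fatou's lemma, so $\calS<\infty$.

Together with Proposition~\ref{P3}(iii) and \S\ref{decay}, this proves part 2 of Theorem~\ref{T1}.

\subsection{Dimensions $n\ge3$}\label{rigid}

As $M$ has no conjugate points, $\tM$ is diffeomorphic to $\RR^n$ and so has one end. Each end of $M$ is simply connected, and therefore lifts to $|\pi_1(M)|$ different ends of $\tM$. Thus $M=\tM$, and $M$ has a single end. A theorem of Croke \cite{Cr} states that a metric on $\RR^n$ which has no conjugate points and is Euclidean outside a compact set is flat. This proves part 1.

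\subsection{Nonpositive curvature}

Let $n=2$ and $\kappa\le0$. Then $\Theta_\gamma\ge1$ for all $\gamma$. By parts 1 and 2, it remains to show that $\calS=\infty$ if $K$ is not hyperbolic.

By (B3), in that case $\kappa$ vanishes along a trapped geodesic. Passing to a minimal set in its closure, we find a recurrent trapped geodesic $c$ along which $\kappa=0$. If $c$ is closed, its iterates give infinitely many terms equal to $1$ in \eqref{defS}.

Suppose $c$ is not closed. Then every short arc of $c$ is a limit of other arcs of $c$, each of which meets it at most once. So at all but countably many points of $c$, zeros of $\kappa$ accumulate along the normal line. It follows that $\kappa$ vanishes to infinite order on $c$. In particular $|\kappa(z)|\le C\,{\rm dist}(z,c)^3$.

Let $T$ be a large integer and $\delta=T^{-2/3}$. The $\delta$-neighborhoods of the arcs $c([k,k+\frac12])$, $1\le k\le T$, lie in $M_2$, and each has area $\gtrsim\delta$. Hence some point $x$ belongs to $\gtrsim T\delta=T^{1/3}$ of them. A lift $\tilde c$ of $c$ is minimizing, so this gives $\gtrsim T^{1/3}$ distinct lifts of $x$ within distance $\delta$ of $\tilde c([0,T+1])$. By convexity of the distance, the geodesics from $\tilde c(0)$ to these lifts stay within $\delta$ of $\tilde c$. Along them $|\kappa|\lesssim T^{-2}$, and so $\Theta\lesssim1$ by \eqref{ric}. Thus $\calS\gtrsim T^{1/3}$ for every $T$. This completes the proof of Theorem~\ref{T1}. \qed

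\subsection{Proof of Corollary \ref{C2}}

The surface has two Euclidean ends and curvature $-f''/f\le0$. If $f''(0)=0$, the curvature vanishes on the closed geodesic $\xi=0$, and $\calS=\infty$. If $f''(0)>0$, then $K$ consists of this geodesic with its two orientations. It is hyperbolic, with $P(1/2)=-\frac12\sqrt{f''(0)/f(0)}<0$. So \eqref{disp} holds, and \eqref{modes} follows from
\[
e^{-itH_m}(\xi,\xi')=\sqrt{f(\xi)f(\xi')}\int_0^{2\pi}e^{it\Delta}\big((\xi,\theta),(\xi',0)\big)\,e^{-im\theta}\,d\theta.
\]

\section{Appendix A: Hankel functions and oscillatory integrals}

We use
\[
F_\nu(\lam,d)=\frac i4\Big(-\frac d{2\lam}\Big)^\nu H^{(1)}_\nu(\lam d),
\]
which is the kernel of $\nu!\,(-\Delta_{\RR^2}-\lam^2-i0)^{-\nu-1}$.

\smallskip
(A1) For $\zeta\ge1$, the function $\zeta^{1/2}e^{-i\zeta}H_\nu^{(1)}(\zeta)$ is a symbol of order zero. As $\zeta\to0$ in a sector, $H_0^{(1)}=\frac{2i}\pi\log\zeta+O(1)$, and $H^{(1)}_\nu\sim c_\nu\zeta^{-\nu}$ with $c_\nu\neq0$ for $\nu\ge1$. These relations may be differentiated. For all $\zeta\ge0$, the Bessel function $\Re H^{(1)}_\nu$ equals $\sum_\pm e^{\pm i\zeta}c_\pm(\zeta)$ with $|c_\pm^{(k)}|\lesssim\la\zeta\ra^{-1/2-k}$.

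\smallskip
(A2) For $\nu\ge1$ we have $(-\Delta_{\RR^2}-\lam^2)F_\nu=\nu F_{\nu-1}$ and $-2\partial_dF_\nu=d\,F_{\nu-1}$. On functions of $d$, the Laplacian of $\tM$ is $\Delta_{\RR^2}+(\partial_d\log\Theta)\partial_d$. Hence \eqref{had} gives
\[
(H-\lam^2)\sum_{\nu\le N}a_\nu F_\nu=\delta_y-(\Delta a_N)F_N.
\]

(A3) For $\beta\in C^\infty(S^1)$, $\omega_0\in S^1$ and $\zeta\ge0$, stationary phase gives
\[
\int_{S^1}e^{i\zeta\omega\cdot\omega_0}\beta(\omega)\,d\omega=\sum_\pm e^{\pm i\zeta}c_\pm(\zeta),\qquad|c_\pm^{(k)}|\le C_k\|\beta\|_{C^{l(k)}}\la\zeta\ra^{-1/2-k},
\]
with $c_\pm$ depending linearly on $\beta$.

\smallskip
(A4) If $\phi$ is real and $|\phi''|\ge\mu$ on an interval, then the integral over that interval satisfies $|\int e^{i\phi}a|\le C\mu^{-1/2}(\sup|a|+\int|a'|)$, with an absolute constant $C$.

\section{Appendix B: Hyperbolic sets}

Here $n=2$. The set $K$ is the maximal invariant subset of $S\Omega$, and it lies in the interior of $S\Omega$. In (B1) and (B2) it is assumed hyperbolic.

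\smallskip
(B1) There are a neighborhood $\mathcal U$ of $K$ and an open cone field in the bundle of normal Jacobi data $(j,j')$ over $\mathcal U$, with the following properties \cite[\S6.4, \S17.4]{KH}. Along an orbit segment in $\mathcal U$, a vector which is in the cone at some time grows at a uniform exponential rate between any two later times. A vector which stays outside the cone along a forward orbit in $\mathcal U$ tends to zero. By compactness there is also $T_1$ such that every orbit segment in $S\Omega$ lies in $\mathcal U$, apart from an initial and a final piece of length $T_1$.

\smallskip
(B2) Let $\mathcal T(T)$ be the set of $v$ with $\phi_{[0,T]}(v)\subset S\Omega$. Then
\[
P(s)=\lim_{T\to\infty}\frac1T\log\int_{\mathcal T(T)}\|D\phi_T(v)\|^{1-s}\,dv.
\]
This is the standard consequence of the volume lemma of Bowen and Ruelle \cite{BR}. A Bowen ball of length $T$ centered in $K$ has volume comparable to the inverse of the unstable Jacobian, and on it $\|D\phi_T\|$ is comparable to that Jacobian. Small such balls about a separated set are disjoint and lie in $\mathcal T(T)$. By shadowing, such balls also cover $\mathcal T(T)$ after a bounded time is removed at each end.

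\smallskip
(B3) If $\kappa\le0$, then $K$ is hyperbolic unless $\kappa$ vanishes identically along some geodesic in $K$. This is Eberlein's criterion \cite{Eb}. It applies to any compact invariant set, since $(jj')'=j'^2-\kappa j^2$ then integrates over a fixed time to a uniformly positive definite form.

\section{Appendix C: The semiclassical propagator}

The operator $e^{it\Delta}$ is the time-one propagator of $-\hbar^2\Delta$ with $\hbar=t$.

\smallskip
(C1) \emph{Coherent states} \cite{CR}. Let the time-one flow of $|\xi|^2$ send $(x_0,\xi_0)$ to $(x_1,\xi_1)$. In normal coordinates at $x_0$ and $x_1$, put $\mathsf A=\partial x_1/\partial x_0$ and $\mathsf B=\partial x_1/\partial\xi_0$. Fix $\epsilon>0$, and let $\psi_t$ be $\exp(i\xi_0\cdot x/t-|x|^2/2\epsilon t)$, cut off to the chart. Up to an error $o(t^{n/4})$ in $L^2$, the function $e^{it\Delta}\psi_t$ is a Gaussian of width $\asymp\sqrt t$ centered at $x_1$, with maximal modulus $|\det(\mathsf A+i\mathsf B/\epsilon)|^{-1/2}$. Rescaling by $\sqrt t$, we conclude that
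\[
\liminf_{t\to0}\|e^{it\Delta}\psi_t\|_{L^\infty}\ge|\det(\mathsf A+i\mathsf B/\epsilon)|^{-1/2}.
\]

(C2) \emph{Van Vleck's formula.} Let $\varphi_0\in C_c^\infty(\RR)$ be even. The operators $\varphi_0(\hbar\sqrt H)$, $0<\hbar\le1$, are bounded on $L^\infty$ by a constant $C_{\varphi_0}$. If $M$ has no conjugate points, then for fixed $T$ and $x\ne y$, as $t\to0^+$,
\[
(4\pi it)^{n/2}\,\big[\varphi_0(2t\sqrt H/T)\,e^{it\Delta}\big](x,y)=\sum_{\gamma:\,y\to x}\varphi_0(d_\gamma/T)\,\Theta_\gamma^{-1/2}e^{id_\gamma^2/4t}+O(t).
\]
Both facts follow by writing the operator as a superposition of the operators $\cos(s\sqrt H)$, where large $|s|$ contributes negligibly. For the second, one inserts the Hadamard parametrix on $\tM$ for bounded $s$, see \cite{Be} and \cite[\S17.4]{Ho}, and applies stationary phase.

\end{document}
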